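# Mirror symmetry and a Torelli theorem for orbifold del Pezzo surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that a Fano orbifold with a $\mathbb Q$-Gorenstein toric degeneration has a Laurent polynomial mirror with the predicted Newton polytope. For surfaces these mirrors are exactly the normalised maximally mutable Laurent polynomials. This proves Conjecture B of Akhtar et al., with one necessary correction: the mirror map is polynomial, and need not be affine. We also prove their Conjectures C and D: the periods determine the mutation class of the polygon and the deformation class of the surface.

## 1. Introduction

Let $N$ be a lattice with dual $M$. Let $P\subset N_{\mathbb R}$ be a Fano polytope and $X_P$ the toric variety of its spanning fan. Put $|n|=\min\{\alpha\ge0:n\in\alpha P\}$. For $g=\sum g_nz^n\in\mathbb C[N]$, let $\operatorname{Tr}g$ be the constant term and let $\pi_g(t)=\sum_d\operatorname{Tr}(g^d)t^d$ be the classical period.

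Let $X$ be a Fano variety with quotient singularities, regarded as an orbifold. Let $J$ be its set of twisted sectors of age less than $1$. Put $\operatorname{wt}(v)=1-\operatorname{age}(v)$, and extend this linearly to $b=\sum b_ve_v\in\mathbb N^J$. The regularised quantum period is
$$\widehat G_X(x,t)=1+\sum_{d\ge2}d!\,t^d\sum_{-K\cdot\beta+\operatorname{wt}(b)=d}\frac{x^b}{b!}\Big\langle \prod_v\mathbf 1_v^{\otimes b_v},\,[\mathrm{pt}]\psi^{d-2}\Big\rangle_{0,\beta}.$$
We use the virtual classes of [AGV]. Other conventions only rescale the $x_v$. We abbreviate $\mathbb Q$-Gorenstein to qG.

Now let $P$ be a polygon. An edge $E$ has a primitive inner normal $u$, a height $h$, a primitive direction $f$, and vertices $\rho$ and $\rho+(\ell h+\varepsilon)f$, where $0\le\varepsilon<h$. Put $T=z^f$. A Laurent polynomial is *$T$-binomial* if its terms on each edge are
$$z^\rho(1+T)^{\ell h}(1+T^\varepsilon),\tag{1}$$
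with the last factor omitted if $\varepsilon=0$. It is *maximally mutable* if it stays Laurent under the substitutions $z^n\mapsto z^n(1+T)^{\langle u,n\rangle}$ along every chain of mutations of $P$. Let $L_P$ be the affine space of maximally mutable $T$-binomial polynomials with Newton polygon $P$ and constant term $0$.

Let $X$ be a generic qG-deformation of $X_P$. The classification programme of [ACC+] consists of four conjectures.

* **A.** The qG-deformation class of $X$ determines the mutation class of $P$.
* **B.** An affine isomorphism $\mathbb C^J\cong L_P$ identifies $\widehat G_X$ with the classical period.
* **C.** The singularity content and the family of periods on the affine space $L_P$ determine the mutation class of $P$.
* **D.** The singularities of $X$ and $\widehat G_X$ determine the qG-deformation class of $X$.

### Previous results

All four conjectures hold when $X$ is smooth [ACC+, KNP]. Tveiten [Tv] computed the genus of the fibres of maximally mutable polynomials. He also showed that the monodromy of the period at $t=0$ determines the singularity content. Corti [Co] sketched a proof of A, due to Hacking.

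Oneto and Petracci [OP] proved a large part of B for surfaces with $\frac13(1,1)$ points, assuming conjectural forms of quantum Lefschetz and of the abelian/non-abelian correspondence. There are unconditional results for individual families, most recently $X_{10}\subset\mathbb P(1,2,3,5)$; see [Go] and its references. To my knowledge, C and D were known only in cases covered by an explicit classification.

For smooth Fano varieties of any dimension, the quantum period is the period of a potential, given a monotone Lagrangian torus [To] or a suitable log Calabi–Yau boundary [Ma, Jo].

### New results

**Theorem 1.** *Let $P$ be a Fano polytope of any dimension. Suppose the general fibre $X$ of a qG-deformation of $X_P$ has quotient singularities. Then there is $W(x)\in\mathbb C[x][N]$, with Newton polytope $P$ and vertex coefficients $1$, such that $\widehat G_X(x,t)=\pi_{W(x)}(t)$.*

**Theorem 2.** *Let $P$ be a Fano polygon and $X$ a generic qG-deformation of $X_P$. There is an isomorphism of varieties $W:\mathbb C^J\to L_P$ with $\widehat G_X(x,t)=\pi_{W(x)}(t)$. In suitable affine coordinates $a_v$ on $L_P$ it has the form*
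$$a_v=x_v+\big(\text{a combination of monomials }x^b\text{ of degree}\ge2\text{ with }\operatorname{wt}(b)\le\operatorname{wt}(v)\big).\tag{2}$$
*For $X=\mathbb P(1,1,5)$, no affine map identifies the periods.*

Thus B is false as worded, and true with "polynomial" in place of "affine". It holds as worded whenever $2\min\operatorname{wt}>\max\operatorname{wt}$, for example when all singularities are $\frac13(1,1)$.

**Theorem 3.** *Let $P,P'$ be Fano polygons, with generic qG-deformations $X,X'$. Each of the following implies that $P$ and $P'$ are mutation equivalent, up to $GL_2(\mathbb Z)$.*

1. *There is an affine isomorphism $L_P\to L_{P'}$ preserving classical periods.*
2. *$X$ and $X'$ have the same singularities, and $\widehat G_X=\widehat G_{X'}$ under the induced identification of sectors.*

Part 1 is C, without the hypothesis on singularity content. Mutation equivalent polygons give qG-deformation equivalent surfaces [ACC+, Theorem 3], so part 2 proves D. By deformation invariance of $\widehat G$, it also gives a new proof of A.

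As in [KY, Ma, Jo], we count rational curves meeting an anticanonical divisor at prescribed points of the domain. The main new observation is that the local contributions to this count, taken at the toric fibre, are multiplicative. This produces a Laurent polynomial without computing them.

## 2. The mirror of a toric degeneration

### 2.1. Curves in the complement of the boundary

Let $\mathfrak X\to S$ be a projective qG family with fibre $X_P$ over $0$, where $S$ is a small ball in a smooth variety. Let $\sigma$ be a relative anticanonical section which cuts out the toric boundary of $X_P$. Assume that over the complement $S^\circ$ of a proper analytic subset, $\mathfrak X$ is a smooth family of orbifolds with no monodromy on $J$. For Theorem 1 we arrange this by restricting to a curve and making a finite base change. The section $\sigma$ exists because $H^1(X_P,-K)=0$.

Put $D_s=\{\sigma=0\}\subset X_s$ and $U_s=X_s\setminus D_s$, so that $U_0$ is the torus $\mathbb T=N\otimes\mathbb C^*$. Let $\mathfrak U$ be the union of the smooth loci of the $U_s$. Choose $r$ with $-rK$ relatively very ample. Its sections, divided by $\sigma^r$, embed each $U_s$ in $\mathbb A^\nu$.

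The *contact order* of a meromorphic arc in $U_s$ is its intersection number with $D_s$. Equivalently, it is $1/r$ times the largest pole order of its coordinates. An arc in $\mathbb T$ with order vector $n\in N$ has contact order $|n|$.

A *framed curve* is a stable genus $0$ curve $(\Sigma,y_1,\dots,y_k)$ with $k=3$ or $4$. Fix $k$ and $d$. Let $Z$ be the manifold of framed curves with $d$ further distinct smooth points $q_1,\dots,q_d$, and put $B=Z\times\mathfrak U$.

Let $\mathcal Q$ be the space of morphisms $\gamma:\Sigma\setminus\{q_i\}\to U_s$ with contact order at most $1$ at each $q_i$ and with $\gamma(y_1)\in\mathfrak U$. It is a locally closed analytic subset of the vector bundle over $Z\times S$ with fibre $H^0(\Sigma,\mathcal O(r\sum q_i))^\nu$. Evaluation at $y_1$ gives a map $\mathcal Q\to B$.

### 2.2. The weight divisor

Let $s\in S^\circ$. Let $\varphi:C\to X_s$ be a genus $0$ twisted stable map with $k$ untwisted markings and any number of twisted markings from $J$. Stabilising the coarse curve with respect to the untwisted markings gives $C\to\Sigma$. Restricting $\varphi$ to the components not contracted in $\Sigma$ gives a rational map $\varphi^\flat:\Sigma\dashrightarrow X_s$. Call $\varphi$ *admissible* if $\varphi^\flat$ sends no component into $D_s$.

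For admissible $\varphi$, the *weight* of $y\in\Sigma$ is the sum of three nonnegative terms:

* the contact orders of $\varphi^\flat$ on the branches at $y$;
* the anticanonical degree of the components of $C$ contracted to $y$;
* the sum of $\operatorname{wt}(v)$ over the twisted markings above $y$.

The first two terms add up to the degree of $\varphi^*(-K)$ over a small neighbourhood of $y$, relative to the trivialisation $\sigma$ on its boundary. Modulo $\mathbb Z$, this degree is the sum of the ages of the markings above $y$, because the nodes are balanced. Hence **weights are nonnegative integers**.

The weights define a divisor $\Delta(\varphi)$ of degree $-K\cdot\beta+\operatorname{wt}(b)$, where $b$ counts the twisted markings. Relative degrees are locally constant, so $\Delta(\varphi)$ varies continuously with $\varphi$. By ampleness and stability, there is no contracted component and no twisted marking above a point of weight $0$.

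Fix *labels* $b_1,\dots,b_d\in\mathbb N^J$. Let $\mathcal M$ be the space of admissible maps over $S^\circ$ with $\varphi(y_1)\in\mathfrak U$, together with an expression $\Delta(\varphi)=q_1+\dots+q_d$ such that $(\Sigma,q)\in Z$ and the twisted markings above $q_i$ are counted by $b_i$. Markings in the same sector are unordered.

This space is a finite covering of an open subset of a space of stable maps. It therefore has a virtual class in rational Borel–Moore homology. By the dimension formula, this class has complex dimension $\dim B$.

**Lemma 2.1.** *The map $\mathcal M\to\mathcal Q|_{S^\circ}$, $\varphi\mapsto\varphi^\flat$, is continuous and proper.*

*Proof.* If $\varphi_j\to\varphi$ as stable maps, then $\varphi_j^\flat\to\varphi^\flat$ locally uniformly away from finitely many points. This gives continuity. Suppose instead that $\varphi_j^\flat\to\gamma$ in $\mathcal Q|_{S^\circ}$. The degrees are bounded, so a subsequence converges to a stable map $\varphi$, and $\varphi^\flat=\gamma$. So $\varphi$ is admissible. By continuity $\Delta(\varphi)=\sum q_i$, with the same labels. ∎

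### 2.3. Local degrees

Suppose $\gamma\in\mathcal Q$ is isolated in its fibre over $B$. It may lie over any point of $S$. It has a neighbourhood $O$ which is finite over a ball $B_1\subset B$ and contains no other point of that fibre. The manifold $B_1|_{S^\circ}$ is connected. By Lemma 2.1, the virtual class of $\mathcal M|_O$ pushes forward to a rational multiple of its fundamental class. Call this multiple $\mu(\gamma)$. It depends on the labels, and has the following properties.

**(P1)** For every point of $B_1$, the number $\mu(\gamma)$ is the sum of $\mu(\gamma')$ over the $\gamma'\in O$ above that point.

**(P2)** If $\gamma$ has contact order greater than $1-\operatorname{wt}(b_i)$ at some $q_i$, then $\mu(\gamma)=0$.

**(P3)** If $\Sigma$ is smooth and $k=4$, forgetting $y_4$ does not change $\mu$.

**(P4)** Let $\Sigma=\Sigma'\cup\Sigma''$ be nodal, with the components framed by $(y_1,y_2,\text{node})$ and $(\text{node},y_3,y_4)$. Suppose the node maps to $\mathfrak U$, and that $\gamma$ and its restrictions $\gamma',\gamma''$ are isolated. Then $\mu(\gamma)=\mu(\gamma')\mu(\gamma'')$.

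Property (P1) is additivity of push-forward. For (P2), the inequality is an open condition which no point of $\mathcal M$ satisfies. Property (P3) holds because the virtual class pulls back under forgetting an untwisted marking.

For (P4), the node has weight $0$. So over the nodal locus and near $\gamma$ we have $\mathcal M=\mathcal M'\times_{\mathfrak U}\mathcal M''$. By the splitting axiom [AGV], its virtual class is the Gysin pull-back of the product class. Choose $O''$ first. Then choose $O'$ so small that the image of the node stays in the part of $\mathfrak U$ over which $O''$ is finite. Gysin maps commute with proper push-forward. Pushing forward the second factor therefore gives $\mu(\gamma'')$, and pushing forward the first gives $\mu(\gamma')$.

**Lemma 2.2.** *Let $k=3$ and let $\gamma$ lie over $s\in S$. Assume:*

1. *each $b_i$ is $0$ or some $e_v$, and $\gamma$ has contact order exactly $1-\operatorname{wt}(b_i)$ at $q_i$;*
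2. *$\mathfrak X\to S$ is a smooth family of orbifolds near the closure of the image of $\gamma$;*
3. *$\mathcal Q_s\to B_s$ is a local homeomorphism at $\gamma$, and the representable lifts of the nearby curves form a family.*

*Then $\mu(\gamma)=1$ if the lift $\varphi$ of $\gamma$ has sector $b_i$ at every $q_i$, where $0$ means untwisted. Otherwise $\mu(\gamma)=0$.*

*Proof.* Let $\varphi_j\in\mathcal M$ with $\varphi_j^\flat\to\gamma$, and consider a limit of the coarse stable maps. By (1), $\gamma$ accounts for the whole degree, so all other components are contracted. At most one marking lies above each point of $\Sigma$, so by stability there are no other components. By (2), the $\varphi_j$ converge to $\varphi$. This is impossible if the sectors do not match.

Suppose they match. By (3), $\varphi$ moves with $\gamma(y_1)$. So $\varphi^*T_{X_s}$ is generically generated by its sections, and its $H^1$ vanishes. Near $\varphi$ the moduli space is therefore smooth over $S$, of the expected dimension and without automorphisms. By (3), its fibre over $s$ maps injectively, hence biholomorphically, onto an open subset of $B_s$. So its map to $B$ is a local isomorphism. ∎

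### 2.4. The toric fibre

Let $I=\{(n,b):n\in P\cap N,\ \operatorname{wt}(b)\le1\}$. A list of elements $(n_i,b_i)\in I$ is *balanced* if $\sum n_i=0$.

Take $s=0$ and $\Sigma=\mathbb P^1$, with coordinate $\tau$ and $y_1=\infty$. The points of $\mathcal Q$ over $(q,p)$ are the curves
$$\gamma(\tau)=p\cdot\prod_i(\tau-q_i)^{n_i},\qquad n_i\in P\cap N,\quad\textstyle\sum n_i=0.\tag{3}$$
The same description holds on each component of a nodal curve. The order vectors are winding numbers, so they are locally constant. On a genus $0$ curve, a divisor of degree $0$ on each component is principal. Hence $\mathcal Q_0\to B_0$ is a local homeomorphism, also at nodal curves.

By (P1), the local degree of (3) depends only on the unordered balanced list $A$. Call it $\mu(A)$, and put $\mu(\emptyset)=1$. By (P3) and (P4),
$$\mu(A\sqcup A')=\mu(A)\mu(A').$$
If $A$ consists of pairs $(\rho,0)$ with $\rho$ a vertex, the curve lies in the smooth locus of $X_P$, and Lemma 2.2 gives $\mu(A)=1$. We call these pairs *vertices* too.

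**Lemma 2.3.** *(a) Let $\Lambda\subset\mathbb N^j$ be defined by homogeneous integral linear equations. Every monoid homomorphism $\Lambda\to(\mathbb C,\times)$ extends to $\mathbb N^j$.*

*(b) Let $I'\subset I$ contain the vertices. Suppose $c,c':I'\to\mathbb C$ are nonzero at the vertices and have the same product over every balanced list in $I'$. Then $c'(n,b)=\chi(n)c(n,b)$ for some character $\chi:N\to\mathbb C^*$.*

*Proof.* (a) The ring $\mathbb C[\Lambda]$ is the invariant ring of a torus acting on $\mathbb C^j$, and the quotient map is surjective.

(b) Each element of $I'$ occurs in a balanced list consisting of copies of itself and vertices. So $c$ and $c'$ have the same support, and some balanced list in the support involves all its elements. Balanced lists therefore generate the kernel of $\mathbb Z^{\mathrm{support}}\to N$. Thus $c'/c$ descends to the image, and then extends to $N$. ∎

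By (a), there is $c:I\to\mathbb C$ with $\mu(A)=\prod_ic(n_i,b_i)$. By (b), applied to the vertices alone, we may assume $c=1$ at the vertices. By (P2), $c(n,b)=0$ when $|n|+\operatorname{wt}(b)>1$. Define
$$W_b=\sum_nc(n,b)z^n,\qquad W(x)=\sum_bx^bW_b.$$

### 2.5. Proof of Theorem 1

Identify $\mathbb A^d$ with the monic polynomials $H(\tau)$ of degree $d$. Let $\mathcal Q^+$ be the space of pairs $(H,\gamma)$, where $\gamma:\mathbb P^1\dashrightarrow U_s$ has coordinates $G_j/H^r$ with $\deg G_j\le rd$, and $\gamma(\infty)\in\mathfrak U$. Scaling $\tau$ makes $\mathcal Q^+$ a positively graded affine cone over $\mathfrak U$.

Over $H=\tau^d$ and $p\in\mathbb T$, the only point is the vertex of the cone, since a map $\mathbb A^1\to\mathbb T$ is constant. This is an open condition on $p$. By the graded Nakayama lemma, $\mathcal Q^+$ is finite over $\mathbb A^d\times\mathfrak U'$ for some neighbourhood $\mathfrak U'$ of $\mathbb T$.

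Fix $p\in\mathfrak U'$ over $s\in S^\circ$, and fix $b$. Consider the graph space of stable maps to $X_s\times\mathbb P^1$ with twisted markings $b$ and degrees $(\beta,1)$, where $-K\cdot\beta+\operatorname{wt}(b)=d$. Let $\mathcal G$ be the locus of those which near $\infty$ are unmarked graphs of maps sending $\infty$ to $p$. It has virtual dimension $d$.

The weight divisor gives a $\mathbb C^*$-equivariant map $\Delta:\mathcal G\to\mathbb A^d$. This map is algebraic. Indeed, Givental's morphism to the space of quasimaps [Gi] gives the monic polynomial $G_0$ cut out by $\sigma^r$. Then $H^r=G_0\prod(\tau-\tau_j)^{r\operatorname{wt}(v_j)}$, with the product taken over the markings, and the coefficients of $H$ are polynomials in those of $H^r$.

The map $\Delta$ is also proper. If $\Delta(\varphi_j)$ converges, then a subsequence of $\varphi_j^\flat$ converges in $\mathcal Q^+$. As in Lemma 2.1, the limiting stable map is admissible and has weight $0$ at $\infty$, so it lies in $\mathcal G$.

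Write $\Delta_*[\mathcal G]^{\mathrm{vir}}=\delta[\mathbb A^d]$. A fixed point of $\mathcal G$ is the constant graph at $p$ with a stable map attached over $0$. Let $\hbar$ be the equivariant parameter. The virtual normal bundle has Euler class $\hbar(\hbar-\psi)$, and $[0]=d!\,\hbar^d[\mathbb A^d]$. Virtual localisation [GP] gives
$$\delta=\frac{d!\,\hbar^d}{b!}\sum_\beta\Big\langle\prod_v\mathbf 1_v^{\otimes b_v},\frac{[\mathrm{pt}]}{\hbar(\hbar-\psi)}\Big\rangle_{0,\beta}.$$
For $d\ge1$ this is the coefficient of $x^bt^d$ in $\widehat G_X$.

We can also compute $\delta$ over a general divisor $q_1+\dots+q_d$. There $\mathcal G$, with its virtual class, is the union of the fibres of the spaces $\mathcal M$ for $k=3$ and $\sum b_i=b$. Since $\mathcal Q^+$ is finite, $\delta$ is the sum of the local degrees of the curves (3). That sum is the coefficient of $x^b$ in $\operatorname{Tr}W(x)^d$. ∎

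The case $d=1$ shows that $\operatorname{Tr}W_b=0$ for every $b$.

## 3. The mirror of a surface is maximally mutable

From now on $P$ is a polygon. For an edge $E$, put $\kappa(n)=\max(0,-\langle u,n\rangle)$ and $C_E=\operatorname{cone}(\rho,\rho+\varepsilon f)$. The *residual points* of $E$ are the interior lattice points of $\operatorname{conv}(0,\rho,\rho+\varepsilon f)$. By Pick's formula there are $\varepsilon(h-1)/2$ of them.

By [ACC+, Lemma 6], qG-deformations of $X_P$ are unobstructed and surject onto the local ones. Take $S$ to be a ball in the bundle of anticanonical sections over a versal family. The singularities of $X$ are those of the cones $C_E$ with $\varepsilon>0$. The explicit local versal families in [ACC+] show that their sectors have no monodromy. So $J$ is the set of residual points, and $\operatorname{age}(v)=|v|$.

If $J=\emptyset$, then $X$ is smooth and Theorem 2 is known. We therefore assume $J\ne\emptyset$.

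### 3.1. Mutability and valuations

For $g\in\mathbb C[N]$ and primitive $u\in M$, the *slice* $g_{-i}$ is the sum of the terms with $\langle u,n\rangle=-i$. Let $R_P$ be the ring of those $g$ for which $(1+T)^{\ell i}$ divides $g_{-i}$, for every edge and every $i>0$.

Put $\Omega=d\log z_1\wedge d\log z_2$. Its poles, among the divisorial valuations of $\mathbb C(N)$, are the toric valuations. The valuations along which it has order $0$ are the prime divisors of the torus and the valuations $\nu_{u,\xi,j}$ [Co, §2]. Here $\nu_{u,\xi,j}$ is obtained by blowing up $j\ge1$ times the point $T=\xi\in\mathbb C^*$ of the toric divisor $D_u$, always on its strict transform.

We have $\nu_{u,\xi,j}(g)\ge0$ exactly when $(T-\xi)^{ij}$ divides $g_{-i}$ for all $i>0$. If $g$ has Newton polygon $P$, this requires $u$ to be the normal of an edge, and each edge allows at most $\ell$ such valuations. So $g$ is regular along at most $\sum_E\ell_E$ of them. It lies in $R_P$ exactly when this number is attained with every $\xi=-1$.

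**Lemma 3.1** (compare [CKPT, §3]). *$L_P$ is the set of $T$-binomial $g\in R_P$ with Newton polygon $P$ and $\operatorname{Tr}g=0$.*

*Proof.* Mutating $\ell$ times at each edge shows that $L_P\subset R_P$. Conversely, $g\in R_P$ stays Laurent under any first mutation $P\to P'$. The substitution preserves $\Omega$. It exchanges one prime divisor of each torus with a valuation having $\xi=-1$, and it preserves the points $-1$ of the toric divisors. The number $\sum\ell_E$ is a mutation invariant [AK]. So the mutated polynomial lies in $R_{P'}$, and we continue by induction. ∎

Let $|g|$ be the maximum of $|n|$ on the support of $g$. The terms attaining it form the *leading part* of $g$. Put $V=\{g\in R_P:|g|<1\}$.

**Lemma 3.2.** *The leading part of a nonconstant $g\in V$ is a combination of the linearly independent polynomials*
$$\Phi_v=z^v(1+T)^{\ell\kappa(v)},\qquad v\in J,\quad |v|=|g|,$$
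*where $T,\ell,\kappa$ refer to the edge of $v$.*

*Proof.* The vertices are primitive, so the leading terms lie in the interiors of the segments $|g|E$. Those on one segment form the slice $g_{-i}$ with $i=|g|h$. Its quotient by $(1+T)^{\ell i}$ is supported on residual points. ∎

### 3.2. Deforming one edge

Fix an edge $E$. We use a version of Ilten's deformation [Il]. For a vertex $n$, the segment of $P$ through $n$ parallel to $E$ has length at least $\ell\kappa(n)$. Hence
$$\text{one of the points } n\pm\ell\kappa(n)f \text{ lies in } P\text{, and only one if }\ell\kappa(n)>0.\tag{4}$$

Choose a basis $u,u'$ of $M$ with $\langle u',f\rangle=1$, and write $w=\chi^u$, $y=\chi^{u'}$ for the corresponding characters of $\mathbb T$. Let $Q=\{m:\langle m,P\rangle\ge-1\}$, and put
$$F(w)=\prod_{l=1}^\ell(1+\lambda_lw),\qquad\vartheta_m=\chi^mF(w)^{\max(0,-\langle m,f\rangle)},\qquad\mathcal A=\bigoplus_{k\ge0}\ \bigoplus_{m\in kQ\cap M}\mathbb C[\lambda]\,\vartheta_m\sigma^k.$$

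This is a ring. To see this, let $m\in kQ$ and $m'\in k'Q$. The only nontrivial case is $\langle m,f\rangle>0>\langle m',f\rangle$; let $j$ be the smaller of the two absolute values. Then $\vartheta_m\vartheta_{m'}=\vartheta_{m+m'}F^j$ is a combination of the $\vartheta_{m+m'+iu}$ with $0\le i\le\ell j$. By (4), $\langle m+m',n\rangle\ge-k-k'+\ell j\kappa(n)$ at every vertex $n$. So these exponents lie in $(k+k')Q$.

The ring $\mathcal A$ is free over $\mathbb C[\lambda]$. At $\lambda=0$ it is the anticanonical ring of $X_P$, which is Gorenstein with canonical module generated in degree $1$. Hence $X_\lambda=\operatorname{Proj}\mathcal A_\lambda$ is a qG-deformation with $\mathcal O(1)=\mathcal O(-K)$ and anticanonical section $\sigma$. By versality it is pulled back from $S$ over a small polydisc.

Take $\lambda$ in this polydisc with distinct nonzero entries. We need three facts.

**(a)** The surface $U_\lambda=\{yy'=F(w),\ w\ne0\}$ is smooth.

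**(b)** Let an arc have order vector $n'$ with respect to $w,y$, and suppose $F(w)$ does not tend to $0$ along it. Then $\vartheta_m$ has order $\min(\langle m,n'\rangle,\langle m,n'+\ell\kappa(n')f\rangle)$. So the contact order is $\max(|n'|,|n'+\ell\kappa(n')f|)$.

**(c)** Arcs with $0\neq n'\in C_E$ are centred in an open set where $X_\lambda$ is the toric surface of $C_E$, with characters $w,y$.

To prove (c), note that the coordinate ring of the chart $w\sigma^h\ne0$ is spanned by the $\vartheta_m$ with $m$ in the dual of the cone over $E$. With $j=\max(0,-\langle m,f\rangle)$ we have $\vartheta_m=\chi^{m+\ell ju}\prod_l(w^{-1}+\lambda_l)^j$. The map $m\mapsto m+\ell ju$ is a bijection onto $C_E^\vee\cap M$. Now invert $\prod_l(w^{-1}+\lambda_l)$.

Call a curve $\gamma\in\mathcal Q$ in $U_\lambda$ *simple* if $F(w\circ\gamma)$ has only simple zeros, none of them a $q_i$, a node or a framing point. Let $n_i'$ be its order vectors. Each point where $w=-1/\lambda_l$ is a zero of exactly one of $y$ and $y'$. Let $p_l$ and $p_l'$ count the two kinds. Then
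$$\sum_in_i'+\Big(\sum_lp_l\Big)f=0,\qquad p_l+p_l'=\sum_i\kappa(n_i').\tag{5}$$
The *type* of $\gamma$ consists of the multiset of pairs $(n_i',b_i)$ and the numbers $p_l,p_l'$.

Conversely, suppose (5) holds and $[n_i',n_i'+\ell\kappa(n_i')f]\subset P$ for all $i$. For general $q$ and $\gamma(y_1)$, the function $w\circ\gamma$ is determined by its divisor, and each choice of the zeros of $y$ gives exactly one simple curve. As in §2.4, the map $\mathcal Q\to B$, pulled back to the $\lambda$-family, is a local homeomorphism at simple curves, including nodal ones. So $\mu$ is locally constant on simple curves.

Now fix $\Sigma=\mathbb P^1$, the points $q_i$ and the values of $w,y$ at $y_1$, and let $\lambda\to0$. All the curves become simple. For each $l$, exactly $\kappa(n_i')$ of the points with $w=-1/\lambda_l$ tend to $q_i$. This gives the following rule.

**(S)** The curves tending to the toric curve (3) are obtained by choosing, for each $i$, which of the $\ell\kappa(n_i)$ zeros of $F$ near $q_i$ are zeros of $y$. If $j_i$ of them are chosen, then $n_i'=n_i-j_if$. The choice is allowed when $[n_i',n_i'+\ell\kappa(n_i)f]\subset P$. By (P1), $\mu(A)$ is the sum of $\mu$ over these curves.

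### 3.3. Leading coefficients

**Proposition 3.3.** *After rescaling by a character of $N$, the polynomial $W_0$ is $T$-binomial. The leading part of $W_{e_v}$ has the same support as $\Phi_v$.*

*Proof.* Let $b$ be $0$ or $e_v$. Let $n$ lie in the cone over $E$, with $|n|=1-\operatorname{wt}(b)$. Choose a balanced list $A$ consisting of $j\ge1$ copies of $(n,b)$ and some vertices, and apply (S).

At a vertex there is exactly one allowed choice, by (4). At a copy of $(n,b)$, fact (b) shows that the contact order is at least $|n|$, with equality exactly when $n'\in C_E$. By (P2), only these choices contribute.

Each contributing curve has the same degree as its toric limit, so it converges without bubbling. At the points corresponding to vertices it therefore passes through smooth points of $X_\lambda$. At the other $q_i$ it lies in the chart (c), where the singularity is qG-rigid. So Lemma 2.2 applies.

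The sector of an arc in the chart (c) is the class of $n'$ modulo the generators of $C_E$. It matches $b=0$ exactly when $n'$ is a generator, and it matches $b=e_v$ exactly when $v$ belongs to $E$ and $n'=v$. Counting the choices in (S) gives $c(n,b)^j=\mu(A)=a^j$. Here $a$ is the coefficient of $z^n$ in (1) if $b=0$, and in $\Phi_v$ if $b=e_v$. This proves the second assertion, and the first up to absolute values.

Now let $A$ be any balanced list of pairs $(n,0)$ with $n\in\partial P$. All curves near (3) have contact order $1$ at each $q_i$. The corresponding stable maps therefore have smooth untwisted domain. Those through a general point are free, hence unobstructed, so $\mu(A)\ge0$. By Lemma 2.3(b), $c$ and $|c|$ differ by a character on these pairs. ∎

### 3.4. Mutability

**Lemma 3.4.** *For a simple curve on $\mathbb P^1$, the number $\mu$ depends only on the type. It is multiplicative under addition of types.*

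*Proof.* First suppose that the integers $k_i=\langle u,n_i'\rangle$ have greatest common divisor $1$. We show that the simple curves of this type form a connected space. They form a finite covering of a connected space of parameters $(q,\gamma(y_1),\lambda)$, so it suffices to show that monodromy is transitive.

Write $w\circ\gamma=c\prod(\tau-q_i)^{k_i}$. We claim that for general $q$ this function has the full symmetric group as its monodromy group. Let $d'$ be the number of nonzero $k_i$. If $d'=2$, the degree is $1$. Otherwise these functions have $d'-2$ moduli, and their total ramification over $\mathbb C^*$ is $d'-2$. Only finitely many covers have a given branch set. So a general one has $d'-2$ distinct simple branch values in $\mathbb C^*$.

The transpositions in the monodromy group generate a normal subgroup. Its orbits define an intermediate cover which is unramified over $\mathbb C^*$. That cover is cyclic, and its degree divides every $k_i$, so it is trivial. A transitive group generated by transpositions is symmetric, which proves the claim.

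Now take $|c|$ so large that all branch values in $\mathbb C^*$ lie in the region swept out by each $-1/\lambda_l$. Moving the $\lambda_l$ independently then permutes each of the $\ell$ fibres arbitrarily and independently. This proves connectedness, so $\mu$ is constant on such a type.

Next we find one such type with $\mu\ne0$. Choose any edge with residual points. Let $\rho_0$ be its first vertex, and let $v$ generate the next ray in the minimal resolution of its residual cone. Then $\rho_0,v$ is a basis of $N$, and $v$ is residual because the edge has height at least $2$. By Proposition 3.3, $c(v,e_v)\ne0$. So a balanced list made from $(v,e_v)$ and all the vertices has $\mu\ne0$. By (S), there is a simple curve $\gamma_0$ with $\mu(\gamma_0)\ne0$ and $\gcd(k_i)=1$.

Let $\gamma$ be any simple curve. Attach a simple curve of the type of $\gamma_0$ and smooth the node. Types add. By (P3) and (P4), $\mu(\gamma)\mu(\gamma_0)$ is the value of $\mu$ on the sum of the types, which has $\gcd(k_i)=1$. So $\mu(\gamma)$ depends only on the type of $\gamma$. The same gluing, for two arbitrary types, gives multiplicativity. ∎

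**Proposition 3.5.** *Every $W_b$ lies in $R_P$.*

*Proof.* Types form a monoid defined by the linear equations (5). By Lemmas 3.4 and 2.3(a), there are constants such that
$$\mu=\prod_ic'(n_i',b_i)\prod_l\alpha_l^{p_l}(\alpha_l')^{p_l'}$$
on simple curves. Put
$$W_b'=\sum_{n'}c'(n',b)\,z^{n'}\prod_l(\alpha_l'+\alpha_lT)^{\kappa(n')},$$
summing over the $n'$ with $[n',n'+\ell\kappa(n')f]\subset P$. Rule (S) says that $\mu(A)$ is the product over $i$ of the coefficient of $z^{n_i}$ in $W_{b_i}'$. By Lemma 2.3(b), the $W_b$ and the $W_b'$ differ by a single character of $N$.

So there is a polynomial $\Psi(T)$ of degree at most $\ell$ such that $\Psi^i$ divides $(W_b)_{-i}$ for all $b$ and all $i>0$. Moreover (1) equals $z^\rho\Psi^h$ times a polynomial in $T$ of degree at most $\varepsilon$. Hence $\Psi$ has $\ell$ nonzero roots, each of multiplicity at least $h$ in (1). The roots of $1+T^\varepsilon$ are simple, and $h\ge2$ if $\varepsilon>0$. So all roots of $\Psi$ equal $-1$. This holds for every edge. ∎

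### 3.5. Proof of Theorem 2

By Lemma 3.1 and Propositions 3.3 and 3.5, $W_0\in L_P$. Hence $L_P=W_0+(V\cap\ker\operatorname{Tr})$.

Put $\theta_v=W_{e_v}$. By the same propositions, its leading part is a nonzero multiple of $\Phi_v$. By Lemma 3.2 and induction on $|g|$, every $g\in V$ is a unique combination of $1$ and the $\theta_v$ with $|v|\le|g|$.

For $b\ne0$ we have $W_b\in V$, $\operatorname{Tr}W_b=0$ and $|W_b|\le1-\operatorname{wt}(b)$. Therefore
$$W(x)=W_0+\sum_va_v(x)\theta_v,$$
with $a_v$ of the form (2). The nonlinear terms of $a_v$ involve only variables of smaller weight. So $x\mapsto a(x)$ is a triangular polynomial automorphism.

For $X=\mathbb P(1,1,5)$, the space $L_P$ consists of the polynomials
$$g=z_1+z_2+z_1^{-1}z_2^{-5}+a_1z_2^{-1}+a_2z_2^{-2},\qquad\pi_g=1+2a_1t^2+3a_2t^3+\cdots.$$
Let $H$ be the hyperplane class and put $e=(l-k_1-2k_2)/5$. By the mirror theorem for toric stacks [CCIT], the following series lies on Givental's cone:
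$$\hbar\sum_{l,k_1,k_2\ge0}\frac{q^la_1^{k_1}a_2^{k_2}}{\hbar^{k_1+k_2}k_1!\,k_2!}\left(\frac{\prod_{c\le0,\ c\in e+\mathbb Z}(H+c\hbar)}{\prod_{c\le e,\ c\in e+\mathbb Z}(H+c\hbar)}\right)^{2}\frac{\mathbf 1_{\{-e\}}}{\prod_{c=1}^l(5H+c\hbar)}.$$
It is homogeneous of degree $1$, where $q,a_1,a_2$ have degrees $\frac75,\frac35,\frac15$. So nonnegative powers of $\hbar$ require $l=0$ and $3k_1+k_2\le5$. Inspecting these terms, the series is
$$\hbar+\Big(a_1+\frac{a_2^3}{150}\Big)\mathbf 1_{1/5}+a_2\mathbf 1_{2/5}+O(\hbar^{-1}).$$
The cubic term comes from $a_2^3(H-\hbar/5)^2/(6\hbar^2)$.

The series is therefore the $J$-function at $x_1=a_1+a_2^3/150$, $x_2=a_2$. Its component along the unit class regularises to $\pi_g$, by the multinomial theorem. Hence
$$\widehat G_X=1+2\Big(x_1-\frac{x_2^3}{150}\Big)t^2+3x_2t^3+\cdots.$$
The coefficients of $t^2$ and $t^3$ force the mirror map, and it is not affine. ∎

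## 4. The Torelli theorem

Under either hypothesis of Theorem 3 we have $\#J=\#J'$. If both sets are empty, the theorem is the known smooth case. So we continue to assume $J\neq\emptyset$. Put $L=\mathbb C(N)$.

### 4.1. The canonical system of a fibre

Take a smooth toric surface whose fan refines the normal fan of $P$. For each edge, blow up $\ell$ times the point $T=-1$ of its divisor. Let $Y$ be the resulting surface and $D$ the strict transform of the toric boundary. Then $\operatorname{div}\Omega=-D$ and $\mathcal O(Y\setminus D)=R_P$.

**Lemma 4.1.** *Let $g\in L_P$. The general fibre of $g$ is irreducible, and its regular differentials are the forms $\theta\,\Omega/dg$ with $\theta\in V$.*

The resulting genus, $1+\#J\ge2$, is the one found in [Tv] and [CKPT].

*Proof.* Let $C\subset Y$ be the closure of a general fibre $g=c$. It meets $D$ transversally, at the roots of the factors $1+T^\varepsilon$. By Bertini it is smooth. It is nef, and $C^2=\sum_Eh_E\varepsilon_E>0$, so it is connected. Since $Y$ is rational, the residue map $H^0(K_Y+C)\to H^0(K_C)$ is bijective. The source consists of the forms $\theta\Omega/(g-c)$, where $\theta\in R_P$ has smaller pole order than $g$ along each component of $D$. This is the condition $\theta\in V$. ∎

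The field $K_P=\mathbb C(g,V)$ does not depend on $g\in L_P$. It is the function field of the canonical image of the generic fibre. So $[L:K_P]\le2$. If the degree is $2$, the hyperelliptic involution sends $\Omega$ to $-\Omega$.

Let $\theta\in V$ be nonconstant. Then $g$ and $\theta$ are algebraically independent. The function $\eta=\Omega/(dg\wedge d\theta)$ has field trace $0$ over $\mathbb C(g,\theta)$, because the trace of the regular differential $\eta\,d\theta$ is a regular differential on $\mathbb P^1$.

### 4.2. Reconstruction from periods

Call a finite field extension of degree $n$ *symmetric* if its Galois closure has group $S_n$. Extensions of degree $1$ or $2$ are symmetric.

**Proposition 4.2.** *Let $g\in L_P$, and let $\theta_1,\dots,\theta_k\in V$ be nonconstant, with $k\geq1$. Put $K=\mathbb C(g,\theta_1,\dots,\theta_k)$. Assume that $K=K_P$, or that $k=1$ and $L/K$ is symmetric. Let $g',\theta_i'$ be data for $P'$ satisfying the same assumption. If*
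$$\pi_{g+\sum a_i\theta_i}=\pi_{g'+\sum a_i\theta_i'}\quad\text{for all }a\in\mathbb C^k,$$
*then $P$ and $P'$ are mutation equivalent.*

*Proof.* **Step 1: the algebra.** Put $A=\mathbb C[g,\theta_1,\dots,\theta_k]$. We use the theorem of Duistermaat and van der Kallen [DvdK]: if the Newton polytope of $G$ contains $0$, then $\operatorname{Tr}G^n\ne0$ for some $n\ge1$.

For $0\ne F\in A$, the theorem applies to $G=Fg^j$ with $j$ large. So the form $\operatorname{Tr}(F_1F_2)$ is nondegenerate on $A$. The relations among the generators of $A$ are therefore determined by the constant terms of the monomials in them. These are given by the periods. We may thus identify $A$ with $A'$, compatibly with the generators and with $\operatorname{Tr}$. Embed the function fields $L,L'$ of the two tori in an algebraic closure of $K$.

**Step 2: the volume form.** Put $\eta=\Omega/(dg\wedge d\theta_1)\in L$, and define $\eta'\in L'$ similarly. Let $\partial_1,\partial_2$ be the derivations dual to $dg,d\theta_1$, and let $\mathcal D=K\langle\partial_1,\partial_2\rangle$.

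Let $n=[L:K]$, and let $\Lambda$ be the complex span of the conjugates of $\eta$. If $n=1$, then $\Lambda$ is the trivial Galois representation. If $n\ge2$, the conjugates sum to $0$ by §4.1, so $\Lambda$ is the standard $(n-1)$-dimensional representation of $S_n$. In both cases $\Lambda$ is irreducible and $L=K(\eta)$.

Connections trivialised by a finite Galois extension correspond to representations of its Galois group. Under this correspondence, $\mathcal D\eta\subset L$ has solution space $\Lambda$. So $\operatorname{Ann}_{\mathcal D}(\eta)$ is a maximal left ideal whose space of solutions is $\Lambda$. The same holds for $\eta'$.

Suppose the two ideals differ. Then $1=\Pi+\Pi'$ with $\Pi\eta=0$ and $\Pi'\eta'=0$. Every nonzero Laurent polynomial on either torus divides a nonzero element of $A$, because it is algebraic over $K$. So we can choose $0\ne a\in A$ with these properties:

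* $A[1/a]$ contains the coefficients of $\Pi$ and $\Pi'$, and is stable under the $\partial_i$;
* the two Laurent rings, with $a$ inverted, are stable under the $\partial_i$ and contain $\eta$ and $\eta'$ respectively.

Let $\Pi^*$ be the formal adjoint of $\Pi$. Fix $j$ large, and let $F\in A$ be arbitrary. Then $\Pi^*(a^jF)\in A$. Since $\Pi\eta=0$, integration by parts shows that
$$\Pi^*(a^jF)\,\Omega=\Pi^*(a^jF)\,\eta\,dg\wedge d\theta_1$$
is the differential of a $1$-form. The factor $a^j$ makes this $1$-form regular on the torus, so $\operatorname{Tr}\Pi^*(a^jF)=0$. The same argument on the second torus gives $\operatorname{Tr}\Pi'^*(a^jF)=0$. Adding, we get $\operatorname{Tr}(a^jF)=0$ for all $F\in A$. This contradicts Step 1.

Hence $\Lambda=\Lambda'$, and so $n=[L':K]$. If $n=1$, then $\eta'$ is a constant multiple of $\eta$. Let $n\ge2$. The image of the Galois group in $GL(\Lambda)$ is identified with $S_n$ in two ways. Both send reflections to transpositions, so they differ by an inner automorphism. Thus $\eta'$ is fixed by the stabiliser of some conjugate of $\eta$. That stabiliser fixes only a line in $\Lambda$, so $\eta'$ is a constant multiple of that conjugate.

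In both cases we obtain an isomorphism $L\cong L'$ which takes $g$ to $g'$ and preserves $\Omega$ up to a constant.

**Step 3: mutations.** By §3.1, the prime divisors of $Y\setminus D$ are exactly the valuations along which $\Omega$ has order $0$ and $g$ is regular. They therefore correspond to those of $Y'\setminus D'$. The components of $D$ and $D'$ are poles of $\Omega$. So $(Y,D)$ and $(Y',D')$ become isomorphic after blow-ups of boundary nodes, and we have two toric models of one log Calabi–Yau surface.

Any two toric models of such a surface are connected, through toric models of the same surface, by toric blow-ups and elementary transformations [HK, Proposition 3.27]; see also [Lu]. On the tori, an elementary transformation is a substitution $z^n\mapsto z^n(T-\xi)^{\langle u,n\rangle}$, up to torus automorphisms. Every intermediate torus lies in $Y\setminus D$, so $g$ is a Laurent polynomial on each. Consecutive Newton polygons are then related by a mutation [ACGK]. ∎

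**Proof of Theorem 3(1).** Choose $g\in L_P$, and let the $\theta_i$ be a basis of $V\cap\ker\operatorname{Tr}$. Transport them by the given affine isomorphism. Then $K=K_P$ and $K'=K_{P'}$, so Proposition 4.2 applies. ∎

### 4.3. The quantum period

For part 2 we must allow for the nonlinear mirror maps. Call $X$ *special* if it has one or two singular points, each of type $\frac1k(1,1)$ for some $k$.

**Lemma 4.3.** *If $X$ is not special, then $K_P=L$.*

*Proof.* Suppose $[L:K_P]=2$, and let $\iota$ be the involution. It permutes the poles of $\Omega$, that is, the toric valuations. It reverses their cyclic order, since it changes the sign of the double residues of $\Omega$. So it fixes at most two of them.

Let $v$ be a residual point of an edge $E$. The leading part of $\theta_v$ lies in the interior of $|v|E$. So among toric valuations, the ratio $\operatorname{ord}(\theta_v)/\operatorname{ord}(W_0)$ attains its maximum only at the normal $u$ of $E$. Hence $\iota$ fixes this valuation, and $X$ has at most two singular points.

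On $D_u$ the involution changes the sign of $dT/T$, so it exchanges $T=0$ and $T=\infty$. Put $j=\kappa(v)$ and write $hv=j\rho+if$. The invariant function $\theta_v^h/W_0^j$ restricts on $D_u$ to a nonzero multiple of $T^i/(1+T^\varepsilon)^j$. Comparing its orders at $0$ and $\infty$ gives $2i=j\varepsilon$.

So all residual points of $E$ lie on one ray. Let $v$ be the primitive one. The triangles $\operatorname{conv}(0,\rho,v)$ and $\operatorname{conv}(0,v,\rho+\varepsilon f)$ contain no further lattice points. Hence $C_E$ has type $\frac1k(1,1)$, and $X$ is special. ∎

**Lemma 4.4.** *Suppose $K_P=L$. Let $v\in J$ have minimal age, and put $\theta=\theta_v$. Then $L/\mathbb C(g,\theta)$ is symmetric for general $g\in L_P$.*

*Proof.* We first show that the general fibre of $\theta$ is irreducible. The integral closure of $\mathbb C[\theta]$ in $L$ lies in $R_P$, since $R_P$ is cut out by valuations. It is the coordinate ring of a smooth rational affine curve dominated by a torus. So it is $\mathbb C[\zeta]$ or $\mathbb C[\zeta^{\pm1}]$. By Lemma 3.2, every nonconstant $F\in R_P$ has $|F|\ge|\theta|$.

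In the first case, $\theta$ is a polynomial of some degree $\delta$ in $\zeta$, and $|\zeta|=|\theta|/\delta$. So $\delta=1$, as required. In the second case $\zeta$ is a monomial, and minimality forces $\theta=c_1\zeta+c_0+c_{-1}\zeta^{-1}$, with both $\zeta$ and $\zeta^{-1}$ in the leading part. This is impossible, since the leading part lies over a single edge.

Let $\Gamma$ be a general fibre of $\theta$. Since $K_P=L$, the functions $W_0$ and $\theta_{v'}$, $v'\in J$, map $\Gamma$ birationally onto a curve in affine space. Up to a scalar, a general $g\in L_P$ is a general linear form on this space.

Project the curve birationally to an affine plane by a general linear map. By Pirola and Schlesinger [PS], the projection of an irreducible plane curve from a point has full symmetric monodromy, except for finitely many points. Applying this to points at infinity, we find that $g|_\Gamma$ has full symmetric monodromy for general $(g,\Gamma)$. This group is contained in the monodromy group of the map $(g,\theta)$, which has the same degree. ∎

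**Proof of Theorem 3(2).** By Theorem 2, $\pi_{W(x)}=\pi_{W'(x)}$ for all $x$. Let $v$ have minimal age, hence maximal weight. By (2), $x_v$ occurs in no nonlinear term. So
$$W(x+ae_v)=W(x)+a\theta_v,\qquad W'(x+ae_v)=W'(x)+a\theta_v'.\tag{6}$$

If the surfaces are not special, take $x$ general. By Lemmas 4.3 and 4.4, Proposition 4.2 applies to the lines (6).

Suppose they are special. The residual points are the multiples of $v$ of age less than $1$ and, if there is a second singular point, the corresponding multiples of a primitive $\bar v$. We have $|v|\le|\bar v|\le\frac23$. By Lemma 3.2, every $F\in V$ is a combination of those powers $\theta_v^j$ and $\theta_{\bar v}^j$ whose norm is at most $|F|$. So $K_P=\mathbb C(W_0,\theta_v,\theta_{\bar v})$. There are three cases, and the same case occurs for $P$ and $P'$.

*One singular point.* Then $K_P=\mathbb C(W_0,\theta_v)$, and Proposition 4.2 applies to (6) with $x=0$.

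*Two points with $|v|+|\bar v|\le1$.* The leading parts of $\theta_v$ and $\theta_{\bar v}$ lie over the interiors of different edges. So $|\theta_v\theta_{\bar v}|<|v|+|\bar v|\le\min(1,2|\bar v|)$. Hence $\theta_v\theta_{\bar v}$ is a polynomial in $\theta_v$ plus a constant multiple of $\theta_{\bar v}$. Thus $\theta_{\bar v}\in\mathbb C(\theta_v)$, and we conclude as in the first case.

*Two points with $|v|+|\bar v|>1$.* Then $\operatorname{wt}(v)<\frac23\le2\operatorname{wt}(\bar v)$. By (2), both mirror maps are linear on the coordinate plane of $x_v,x_{\bar v}$. So Proposition 4.2 applies to $W_0,\theta_v,\theta_{\bar v}$. ∎
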